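\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Fock}{\mathsf F}
\newcommand{\rr}{\mathbf r}
\newcommand{\vac}{\mathbf 1}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pr}{\operatorname{pr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\setlist{nosep}
\title{\bfseries A Residue Formula for the Quantum Gelfand--Dickey\\ Hamiltonians and Their Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
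\begin{document}
\maketitle

\begin{abstract}
We prove a quantum version of the formula $\Res L^{s/N}$. For every $N\ge2$ and every central charge it gives commuting Hamiltonians in the universal $W_N$-algebra, one for each spin $s$ not divisible by $N$. They span the centralizer of any one of them of spin at least two. The formula is the residue of the trace of $m$ Miura operators in a finite-dimensional module over a rational Cherednik algebra, continued to $m=s/N$. For $N=2$ it is a closed form for the quantum KdV Hamiltonians that Zhao obtained by a finite recursion. We then compute the spectrum. The highest-weight eigenvalues of all spins are the WKB periods predicted by the ODE/IM correspondence. At every level, each joint eigenvalue is given by the periods of an explicit operator attached to a solution of Litvinov's Bethe equations.
\end{abstract}

\tableofcontents

\section{Introduction}
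The conserved quantities of the KdV equation, and of the $N$-th Gelfand--Dickey hierarchy, come from one formula \cite{GD}. For $L=\partial^N+U_2\partial^{N-2}+\dots+U_N$ they are the classes, modulo total derivatives, of
\begin{equation}\label{eq:GD}
 \Res L^{s/N},\qquad s\ge1,\quad N\nmid s .
\end{equation}
In the quantum problem the differential polynomials in the $U_k$ are replaced by the universal $W$-algebra $\W$ of $\mathfrak{sl}_N$, which is the Virasoro vertex algebra when $N=2$. One looks for classes in $\W/\partial\W$ that commute under the zeroth product.

Feigin and Frenkel \cite{FF} proved that such classes exist at generic central charge. Zhao \cite{Zhao} treated $N=2$ at every central charge. He constructed the Hamiltonians by inverting a unipotent operator in each weight, and showed that they span the centralizer of the one of weight four. We extend his theorem to all $N$ and to the centralizer of any higher Hamiltonian. We also replace the inverse by an analogue of \eqref{eq:GD}, which allows us to find the eigenvalues.

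\begin{quote}
\textbf{Main results (Theorems~\ref{thm:main} and~\ref{thm:spec}).}
Let $D_1,\dots,D_m$ be the Dunkl operators, $J_1,\dots,J_N$ the Miura currents, and $\tau$ the normalized Cherednik trace. The classes
\[
 \boxed{I_s=\Res\,\tau\Bigl(\prod_{i=1}^N\prod_{a=1}^m\bigl(D_a+J_i(w_a)\bigr)\Bigr)\Big|_{m=s/N}}
\]
commute in $\W/\partial\W$. At every central charge they span the centralizer of each nonzero $I_{s'}$ with $s'\ge2$. Every joint eigenvalue at level $\ell$ of a Fock module is the sequence of WKB periods of the equation
\[
 f(\theta)\frac{Q(\theta+\kappa)Q(\theta-1-\kappa)}{Q(\theta)Q(\theta-1)}\,\psi
 =\lambda z^\kappa(1-z)\psi,\qquad\theta=z\partial_z .
\]
Here $f$ encodes the highest weight, $\kappa$ encodes the central charge $c\ne N-1$, and $Q$ is a polynomial of degree $\ell$ satisfying the Bethe relation \eqref{eq:bethe}.
\end{quote}

The case $\ell=0$ is the ODE/IM prediction for local integrals of motion \cite{DT,BLZ2,DDT}. The earlier arguments known to us either use the asymptotic expansions of transfer and $Q$-operators proposed in the approach of \cite{BLZ1}, or compare finitely many spins \cite{IZ,KP}. The free-fermion point $c=-2$ is treated in \cite{MR}, and at all spins in \cite{Zhou}. The Bethe equations were proposed by Litvinov \cite{Lit} for the intermediate long wave hierarchy. They were established for its quantum toroidal version in \cite{FJMM2} and derived for the affine Yangian in \cite{LV}. The local hierarchy is a singular limit of those systems, studied for the first few spins in \cite{PW}.

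We use Proch\'azka's observation that products of Miura operators are Calogero operators \cite{Pro}. Gaiotto and Rap\v c\'ak \cite{GR} developed it into a relation between $W$-algebras and the algebras generated by those operators. The argument has four parts.
\begin{enumerate}[label=(\roman*)]
\item A product of $m$ Miura operators becomes a matrix differential operator in one variable. Its normalized trace depends polynomially on $m^{\pm1}$.
\item At $m=s/N$ the residue of this trace is invariant under cyclic permutation of the currents. This replaces the affine screening condition of \cite{FF}.
\item A lemma on dispersionless flows turns cyclic invariance into commutativity and uniqueness.
\item In the Jack basis the trace is a sum over lattice paths, which is a WKB period. Cyclicity of the trace also gives the Bethe ansatz.
\end{enumerate}

We do not treat other Lie types. Nor do we identify our excited-state operators with the ``monster potentials'' of \cite{BLZ3}.

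Section~\ref{sec:trace} constructs the trace, and Section~\ref{sec:formula} contains the formula and the two theorems. Sections~\ref{sec:flows} and~\ref{sec:comm} prove the first theorem. Sections~\ref{sec:vac} and~\ref{sec:bethe} prove the second. The appendix compares the result with direct Virasoro calculations.

\section{Miura operators and Cherednik traces}\label{sec:trace}
\subsection{The $W$-algebra and its local functionals}\label{sec:W}
Fix $N\ge2$. Let $\pi=\C[\partial^kJ_i:1\le i\le N,\ k\ge0]$ be the Heisenberg vertex algebra with $J_i(z)J_j(w)\sim\hbar\delta_{ij}(z-w)^{-2}$. Its elements are written as commutative differential polynomials. We have $\pi=\pi^0\otimes\pi^1$, where $\pi^0$ is generated by the differences $J_i-J_j$ and $\pi^1$ by $\sum J_i$. Let $\pr:\pi\to\pi^0$ be the substitution $J_i\mapsto J_i-\frac1N\sum J_j$. Put
\[
 L=(\epsilon\partial+J_1)\cdots(\epsilon\partial+J_N),\qquad
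 \pr L=(\epsilon\partial)^N+\sum_{k=2}^NU_k(\epsilon\partial)^{N-k}.
\]
For $\hbar\ne0$, the ordered normally ordered monomials in the $\partial^jU_k$ form a basis of a vertex subalgebra $\W\subset\pi^0$. It is the universal principal $W$-algebra of $\mathfrak{sl}_N$ \cite{FL,AM}, with
\[
 \omega=-U_2/\hbar,\qquad c=(N-1)\bigl(1-N(N+1)\epsilon^2/\hbar\bigr).
\]
Every $c\in\C$ occurs. The coefficients of $L$ lie in $\W\otimes\pi^1$.

The \emph{differential degree} on $\pi$ counts derivatives. A Wick contraction in a normally ordered product raises it by two. The lowest terms of our basis of $\W$ are therefore the monomials of
\[
 \Pc=\C[\partial^j\pr e_k(J):2\le k\le N,\ j\ge0],
\]
where $e_k$ is the elementary symmetric polynomial. Thus each weight space of $\W$ has constant dimension and depends polynomially on $(\epsilon,\hbar)\in\C^2$. At $\hbar=0$ it is the classical $W$-algebra.

A polynomial of positive weight is a total derivative exactly when its variational derivatives vanish. The Jacobian of the $e_k$ is nonzero, so $\Pc/\partial\Pc$ embeds in $\pi^0/\partial\pi^0$. Hence so does
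\[
 \Fc:=\W/\partial\W .
\]
Moreover $\Fc$ has a basis, polynomial in $(\epsilon,\hbar)$, whose lowest terms form a fixed basis of $\Pc/\partial\Pc$. We consider positive weights only.

The bracket $\{[a],[b]\}=\hbar^{-1}[a(0)b]$ is polynomial in $\hbar$ and raises the differential degree. If $\bar a,\bar b$ are the lowest terms of $a,b$, its first possible term is $[\Xc\bar b]$. Here $\Xc$ is the derivation commuting with $\partial$ such that $\Xc J_i=\partial(\delta\bar a/\delta J_i)$.

Rescaling the currents identifies $(\epsilon,\hbar)$ with $(\alpha\epsilon,\alpha^2\hbar)$. Unless stated otherwise we take
\[
 \epsilon=1,\qquad\hbar=\kappa(\kappa+1).
\]

\subsection{Products of Miura operators}
Let $\wp(w)$ be $w^{-2}$ or $(2\sinh\frac w2)^{-2}$. Write $\wp_{ab}=\wp(w_a-w_b)$ and $\partial_a=\partial/\partial w_a$, and put
\[
 \Hc=\sum_a\partial_a^2-2\hbar\sum_{a<b}\wp_{ab},\qquad
 M(u)=\sum\ \prod_{\{a,b\}\text{ matched}}\hbar\wp_{ab}\prod_{a\text{ unmatched}}(\partial_a+u).
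\]
The second sum runs over the partial matchings of $\{1,\dots,m\}$. Let $s_{ab}$ be the transposition, and set
\[
 \Delta=\prod_{a<b}(w_a-w_b),\qquad D_a=\partial_a-\kappa\sum_{b\ne a}\frac{1-s_{ab}}{w_a-w_b}.
\]
The following lemma is known; see \cite{OOS,Pro}.

\begin{lemma}\label{lem:fusion}
We have $[\Hc,M(u)]=0$. If $\wp=w^{-2}$, then $\Delta^\kappa M(0)\Delta^{-\kappa}=D_1\cdots D_m$ on symmetric functions.
\end{lemma}
\begin{proof}
Let $M_{abc}$ be the operator $M(u)$ in the variables other than $w_a,w_b,w_c$. In the commutator, the terms involving only two indices cancel, leaving
\[
 [\Hc,M(u)]=2\hbar^2\sum_{a<b}\sum_{c\ne a,b}\wp'_{ab}(\wp_{bc}-\wp_{ac})M_{abc}.
\]
The coefficient of each $M_{abc}$ vanishes by the addition theorem for $\wp$.

In the rational case $\Hc=\Delta^{-\kappa}(\sum D_a^2)\Delta^\kappa$ on symmetric functions, and the $D_a$ commute. So $\Delta^{-\kappa}D_1\cdots D_m\Delta^\kappa-M(0)$ commutes with $\Hc$. It is homogeneous of degree $-m$ and has order less than $m$. Its principal symbol is thus of negative degree in $w$, has poles only on $\Delta=0$, and is constant on the lines $w+tp$. Letting $t\to\infty$ shows that the symbol is zero.
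\end{proof}

Let $L(w_a)$ be the operator in $\partial_a$ whose coefficients are the fields of the coefficients of $L$. Write $J_i(w)=\sum_k\partial^kJ_i\,w^k/k!$. Conjugation by the symmetric function $\exp\sum_a\int_0^{w_a}J_i$ adds $J_i(w_a)$ both to $\partial_a$ and to $D_a$. Wick's theorem and Lemma~\ref{lem:fusion} therefore give, on symmetric functions,
\begin{equation}\label{eq:fusion}
 \Delta^\kappa L(w_1)\cdots L(w_m)\vac\,\Delta^{-\kappa}=\Lc:=\Lc_1\cdots\Lc_N,
 \qquad\Lc_i:=\prod_{a=1}^m\bigl(D_a+J_i(w_a)\bigr).
\end{equation}

\subsection{The normalized trace}
Separate the centre of mass:
\[
 w=\tfrac1m\textstyle\sum_aw_a,\qquad X_a=w_a-w,\qquad\xi=\tfrac1m\partial_w,\qquad Y_a=D_a-\xi .
\]
The $X_a,Y_a$ and $S_m$ generate the rational Cherednik algebra of type $A_{m-1}$. Suppose $\kappa=n/m$, with $m\ge2$ and $n\ge1$ coprime. By \cite[\S1]{BEG}, the module $\C[X]$ then has a finite-dimensional graded quotient whose $S_m$-invariant part $V=V_{m,n}$ satisfies
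\begin{equation}\label{eq:dim}
 \dim V=\frac1m\binom{m+n-1}{n}.
\end{equation}
These points $(m,\kappa)$ are Zariski dense in $\C^2$. We regard $R=\C[m^{\pm1},\kappa]$ as a ring of functions on them.

An \emph{index sum} is an expression $\sum_{a_1,\dots,a_r=1}^m\mathsf w$, where $\mathsf w$ is a fixed word in the letters $X_{a_j},Y_{a_j}$. Its \emph{length} is the number of letters. Its \emph{degree} is the number of $X$'s minus the number of $Y$'s. Index sums act on every $V_{m,n}$ and are closed under products. Examples are $t_{ij}=\sum_aX_a^iY_a^j$. Treating the rank as a parameter in this way is in the spirit of \cite{EKR}.

\begin{lemma}[Polynomial dependence on the rank]\label{lem:tau}
For every index sum $A$, the function $\tau(A):=\operatorname{tr}_VA/\dim V$ belongs to $R$.
\end{lemma}
\begin{proof}
\textbf{Step 1. Straightening.} With $s_{aa}=1$,
\[
 [Y_a,X_b]=\delta_{ab}\Bigl(1-\kappa\sum_cs_{ac}\Bigr)+\kappa s_{ab}-\frac1m,\qquad
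 s_{ab}X_c=\bigl(X_c+(\delta_{ac}-\delta_{bc})(X_b-X_a)\bigr)s_{ab},
\]
and the second identity also holds for $Y$. A transposition moved to the right end acts trivially on invariants. Interchanging two adjacent letters therefore changes an index sum by a fixed $R$-combination of index sums of the same degree, shorter by two. So every index sum is an $R$-combination of ordered monomials in the $t_{ij}$ with $i+j\ge2$. Let $\mathcal S$ be the commutative polynomial ring over $R$ on these symbols, graded by length.

On symmetric polynomials an index sum is a differential operator, whose principal symbol is obtained by letting the letters commute. For large $m$, any finite set of the symbols $t_{ij}$ is algebraically independent. Hence the longest part of a straightened commutator is the Poisson bracket induced by $\{Y_a,X_b\}=\delta_{ab}-1/m$. For $v=(k,l)$ put $\mathcal E(v)=\sum_ae^{kX_a+lY_a}$. This bracket is
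\[
 \{\mathcal E(v),\mathcal E(v')\}=(v\wedge v')\bigl(\mathcal E(v+v')-\tfrac1m\mathcal E(v)\mathcal E(v')\bigr),
 \qquad v\wedge v'=lk'-kl'.
\]

\textbf{Step 2. Induction on length.} Let $d>0$, and assume the lemma in lengths less than $d$. Then $\tau$ induces an $R$-linear map $\phi$ from $\mathcal S_d$ to the space of functions of $(m,n)$ modulo $R$. This map kills Poisson brackets. Extend it by zero to the other lengths. Applying it to $\{\mathcal E(v_1),\mathcal E(v_2)\cdots\mathcal E(v_r)\}$ gives
\[
 \frac1m\Bigl(v_1\wedge\sum_{j\ge2}v_j\Bigr)\,\phi\Bigl(\prod_j\mathcal E(v_j)\Bigr)
 =\sum_{j\ge2}(v_1\wedge v_j)\,\phi\Bigl(\mathcal E(v_1+v_j)\prod_{k\ne1,j}\mathcal E(v_k)\Bigr).
\]
For $r\ge2$ the factor on the left is a nonzero polynomial in the $v_j$. By induction on $r$ it suffices to show that $\phi(\mathcal E(v))=0$. The $t_{ij}$ with $i+j=d\ge2$ span a nontrivial irreducible module over $\mathfrak{sl}_2=\langle t_{20},t_{11},t_{02}\rangle$. They are therefore sums of brackets, and $\phi=0$.
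\end{proof}
The proof is also an algorithm for computing $\tau$.

\subsection{Pseudodifferential families}
Let $\mathcal O$ be a commutative differential algebra. We use combinations of index sums with coefficients in $R\otimes\mathcal O$. Infinite combinations are allowed if the degrees are bounded below and each degree occurs finitely often. They act on each $V$ by a finite sum, and $\tau$ sees only degree zero. Two combinations are identified if they agree on every $V_{m,n}$.

For $\nu\in\Z$, let $\Psi^\nu$ consist of the series $A=\sum_{j\ge j_0}A_j\xi^{\nu m-j}$ with such coefficients. The rule
\[
 \xi^\alpha b=\sum_{r\ge0}\binom\alpha rm^{-r}(\partial^rb)\,\xi^{\alpha-r}
\]
defines a product $\Psi^\nu\times\Psi^{\nu'}\to\Psi^{\nu+\nu'}$. For $A\in\Psi^N$ and $s\ge1$ put
\begin{equation}\label{eq:Tr}
 \boxed{\Tr_sA:=\tau(A_{s+1})\big|_{m=s/N}\pmod{\partial\mathcal O[\kappa]}.}
\end{equation}
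At $m=s/N$, the term selected here is the coefficient of $\xi^{-1}$.

\begin{lemma}\label{lem:cyc}
If $A\in\Psi^\nu$ and $B\in\Psi^{N-\nu}$, then $\Tr_s(AB)=\Tr_s(BA)$. This remains true if the coefficients of $B$ lie in a differential $\mathcal O$-module.
\end{lemma}
\begin{proof}
Take $A=a\xi^\alpha$ and $B=b\xi^\beta$. After integration by parts, the relevant coefficient of the commutator contributes
\[
 m^{-r}\Bigl(\binom\alpha r-(-1)^r\binom\beta r\Bigr)\tau(a\,\partial^rb),
 \qquad\alpha+\beta-r=Nm-s-1 .
\]
At $m=s/N$ we have $\alpha+\beta=r-1$, and the two binomial terms cancel.
\end{proof}

\section{The residue formula and the main theorems}\label{sec:formula}
\subsection{The Hamiltonians}
Take $\mathcal O=\pi$ and expand $J_i(w+X_a)$ in powers of $X_a$. With $\Theta_i=\sum_{k\ge2}t_{k0}\,\partial^{k-1}J_i/k!$, we have
\[
 \Lc_i=e^{-\Theta_i}\sum_{k\ge0}e_k(Y)(\xi+J_i)^{m-k}\,e^{\Theta_i}\in\Psi^1 .
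\]
Define
\begin{equation}\label{eq:Is}
 \boxed{I_s:=\Tr_s(\Lc_1\cdots\Lc_N),}\qquad
 h_s:=\Res_\xi\prod_i(\xi+J_i)^{s/N}=\sum_{|\alpha|=s+1}\prod_i\binom{s/N}{\alpha_i}J_i^{\alpha_i}.
\end{equation}
The polynomial $h_s$ is nonzero exactly when $N\nmid s$. Let $\gamma$ be the automorphism $J_i\mapsto J_{i+1}$ of $\pi$, with indices modulo $N$.

\begin{proposition}\label{prop:Is}
The class $I_s$ belongs to $\Fc$, has weight $s+1$, and is $\gamma$-invariant. Its derivative-free part is $h_s$.
\end{proposition}
\begin{proof}
Write $\Lc=\sum A_j\xi^{Nm-j}$. The degree-$d$ part of $A_j$ has weight $j+d$, which gives the weight. For constant currents, $\Lc=\prod_{i,a}(\xi+J_i+Y_a)$ has degree-zero part $\prod_i(\xi+J_i)^m$. This gives $h_s$. Invariance under $\gamma$ is Lemma~\ref{lem:cyc}.

Adjoin a differential indeterminate $\varphi$. The first variation of $\Lc$ under the simultaneous shift $J_i\mapsto J_i+\partial\varphi$ is $[\Lc,\sum_a\varphi(w+X_a)]$, which has zero trace. Hence $\sum_i\delta I_s/\delta J_i=0$, and $I_s=\pr I_s$.

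Now fix $(m,n)$. By \eqref{eq:fusion}, $\Lc$ sends symmetric polynomials to series with coefficients in $\W\otimes\pi^1$. Apply it to $w^kv$, for $k\ge0$ and $v\in V$, and set $w=0$. This shows that $A_j\in\operatorname{End}V\otimes\W\otimes\pi^1$. Thus $\pr\tau(A_{s+1})\in\W$ on a Zariski dense set of $(m,\kappa)$. The weight spaces of $\W$ have constant dimension, so the inclusion holds for all $m\ne0$ and all $\kappa$.
\end{proof}

\begin{theorem}[Main theorem]\label{thm:main}
The classes $I_s$ extend, by rescaling, to classes polynomial in $(\epsilon,\hbar)$. The following hold for every $N\ge2$ and every $(\epsilon,\hbar)\in\C^2$, and hence at every central charge.
\begin{enumerate}[label=(\roman*)]
\item \emph{Commutativity.} We have $\{I_{s'},I_s\}=0$ for all $s,s'\ge1$. The class $I_s$ is nonzero exactly when $N\nmid s$.
\item \emph{Uniqueness.} If $s'\ge2$ and $N\nmid s'$, the kernel of $\{I_{s'},\cdot\}$ in weight $s+1$ of $\Fc$ is $\C I_s$.
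\item \emph{Classical limit.} At $\epsilon=1$ and $\hbar=0$, $I_s=[\Res L^{s/N}]$.
\end{enumerate}
\end{theorem}
For $N=2$, uniqueness gives $I_{2k-1}=\binom{k-1/2}{k}(-\hbar)^k[H^{(c)}_{2k}]$, where $H^{(c)}_{2k}$ is the vector constructed in \cite{Zhao}.

\subsection{The eigenvalues}
For $u\in\C^N$, let $\Fock=\C[J_{i,-k}:k\ge1]\,|u\rangle$ be the Fock module, with $J_{i,0}=u_i$ and $J_{i,k}=\hbar k\,\partial/\partial J_{i,-k}$ for $k\ge1$. Let $\Fock_\ell$ be its level-$\ell$ part, and let $\Fock^0_\ell\subset\Fock_\ell$ consist of the polynomials in the differences $J_{i,-k}-J_{j,-k}$. For generic parameters $\bigoplus_\ell\Fock^0_\ell$ is a Verma module over $\W$.

Zhu's change of coordinates \cite{Zhu} assigns to each $a\in\pi$ a field $a(w)$ on the cylinder. It satisfies $J_i(w)=\sum_kJ_{i,k}e^{-kw}$, $(\partial a)(w)=\partial_wa(w)$, and
\begin{equation}\label{eq:zhu}
 a_1(w+X_1)\cdots a_m(w+X_m)=\bigl(Y(a_1,X_1)\cdots Y(a_m,X_m)\vac\bigr)(w).
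\end{equation}
The constant term $\hat I_s$ of $I_s(w)$ is the usual local integral of motion. For example, $\hat I_1=-\frac\hbar N(L_0-\frac c{24})$.

Let $F\in y^N(1+y^{-1}\C[[y^{-1}]])$ and $\rho=z^{-\kappa}(1-z)^{-1}$. The powers of the pseudodifferential operator $\rho F(\theta)$ have the form
\[
 (\rho F(\theta))^m=\rho^m\sum_{j\ge0}R_j\,\theta^{Nm-j},\qquad R_j\in\C[m,\kappa,(1-z)^{-1}].
\]
Define
\begin{equation}\label{eq:period}
 E_s(F):=\frac{\oint\rho^mR_{s+1}\,dz/z}{\oint\rho^m\,dz/z}\bigg|_{m=s/N},
\end{equation}
with a Pochhammer contour around $0$ and $1$. By the beta integral, this ratio is obtained from $R_{s+1}$ by the substitution
\begin{equation}\label{eq:beta}
 (1-z)^{-j}\longmapsto\frac{((1+\kappa)m)_j}{(m)_j},\qquad(a)_j=a(a+1)\cdots(a+j-1).
\end{equation}
We take \eqref{eq:beta} as the definition for all $\kappa$.

Up to a factor $-s$ and an exact form, the numerator of \eqref{eq:period} integrates the coefficient of $\lambda^{-s/N}$ in $d\log\psi$, where $\psi$ is the WKB solution of $F(\theta)\psi=\lambda z^\kappa(1-z)\psi$; see \cite{Wil}. For $F=y^2-p^2$, $\kappa=1/\alpha$ and $z\propto x^{2\alpha}$, this is the Schr\"odinger equation of \cite{DT,BLZ2}, with potential $x^{2\alpha}+l(l+1)x^{-2}$.

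For $Q(y)=\prod_{j=1}^\ell(y-x_j)$ put
\[
 f(y)=\prod_i(y+u_i),\qquad
 g(v)=1-\frac\hbar{v(v-1)}=\frac{(v+\kappa)(v-1-\kappa)}{v(v-1)},\qquad
 f_Q(y)=f(y)\prod_jg(y-x_j).
\]
The \emph{Bethe relation} states that $Q(y)$ divides
\begin{equation}\label{eq:bethe}
 f(y+1)Q(y-1)Q(y-\kappa)Q(y+1+\kappa)+f(y)Q(y+1)Q(y+\kappa)Q(y-1-\kappa).
\end{equation}
Call $Q$ \emph{admissible} if $f(x_j)\ne0$ and $x_j-x_k\notin\{0,1,\kappa,1+\kappa\}$ for $j\ne k$. For admissible $Q$ and $\hbar\ne0$, the relation is Litvinov's system
\[
 \frac{f(x_j+1)}{f(x_j)}=\prod_{k\ne j}\sigma(x_j-x_k),\qquad\sigma(v):=\frac{g(v)}{g(-v)}.
\]

\begin{theorem}[Spectrum]\label{thm:spec}
Let $N\ge2$, $\kappa\in\C$ and $u\in\C^N$.
\begin{enumerate}[label=(\roman*)]
\item \emph{Highest weight.} For all $s\ge1$, $\hat I_s|u\rangle=E_s(f)|u\rangle$.
\item \emph{Bethe vectors.} If $\hbar\ne0$, each admissible solution $Q$ of degree $\ell$ gives a nonzero joint eigenvector in $\Fock^0_\ell$, with eigenvalues $E_s(f_Q)$.
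\item \emph{Completeness.} There is a monic polynomial $\hat Q(y)$ of degree $\ell$ whose coefficients are commuting operators on $\Fock^0_\ell$, polynomial in $\kappa$ and $u$, with the following properties. It satisfies the Bethe relation, and on $\Fock^0_\ell$
\[
 \boxed{\hat I_s=E_s(f_{\hat Q})\quad\text{for all }s\ge1 .}
\]
In particular, every joint eigenvalue comes from a solution of the Bethe relation.
\end{enumerate}
\end{theorem}

\section{Dispersionless flows and their conserved densities}\label{sec:flows}
\subsection{Densities containing derivatives}
The scalar case of the next lemma uses the same grading operator as \cite{Zhao}; see also \cite{LZ}.

\begin{lemma}\label{lem:hydro}
In local coordinates $\lambda_k$, let $\Xc$ be the derivation commuting with $\partial$ such that $\Xc\lambda_k=v_k(\lambda)\,\partial\lambda_k$. Suppose that the $v_k$ are distinct and that $\partial v_k/\partial\lambda_k\ne0$ for all $k$. If $a$ has differential degree $p\ge1$ and $\Xc a$ is a total derivative, then all variational derivatives of $a$ vanish.
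\end{lemma}
\begin{proof}
Put $\omega_k=\delta a/\delta\lambda_k$. The variational derivatives of $\Xc a$ vanish, which reads
\begin{equation}\label{eq:cosym}
 (\Xc-v_k\partial)\omega_k=(\partial v_k)\,\omega_k-\sum_j\frac{\partial v_j}{\partial\lambda_k}(\partial\lambda_j)\,\omega_j .
\end{equation}

\textbf{Step 1. Simple waves.} Set the derivatives of all $\lambda_l$ with $l\ne k$ equal to zero. The right side of \eqref{eq:cosym} then vanishes. Use $v=v_k$ as the coordinate. We get
\[
 \Xc-v\partial=v'\mathsf E+\mathsf N,\qquad
 \mathsf E=v'\frac\partial{\partial v'}+\sum_{j\ge2}(j+1)v^{(j)}\frac\partial{\partial v^{(j)}},
\]
where $\mathsf N$ does not involve $v'$. The operator $\mathsf E$ is diagonal on monomials, with positive eigenvalues in positive differential degree. Considering the highest power of $v'$ shows that the restriction of $\omega_k$ is zero.

\textbf{Step 2. Terms with the fewest factors.} Count the differentiated factors in each monomial. Suppose some $\omega_k$ is nonzero. Let $\omega_k^\circ$ be the part of $\omega_k$ with the least count occurring among all the $\omega_j$. At that count, \eqref{eq:cosym} gives
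\[
 \sum_l(v_l-v_k)\sum_{j\ge1}\lambda_l^{(j+1)}\frac{\partial\omega_k^\circ}{\partial\lambda_l^{(j)}}=0 .
\]
If $\omega_k^\circ$ contained derivatives of some $\lambda_l$ with $l\ne k$, the highest one would produce a term that does not cancel. So $\omega_k^\circ$ is unchanged by the restriction in Step~1, and vanishes for every $k$. This is a contradiction.
\end{proof}

\subsection{Two flows}
We identify the hyperplane $\sum J_i=0$ with $\C^N$ modulo simultaneous translation. Let $P(\xi)=\prod_i(\xi+J_i)$ have critical points $\xi_1,\dots,\xi_{N-1}$ and critical values $\lambda_k$. Put $\rr_k=\bigl((\xi_k+J_i)^{-1}\bigr)_i$. At a generic point these vectors form an orthogonal basis of the hyperplane, by partial fractions. Also $d\log\lambda_k=\rr_k\cdot dJ$. Thus the $\lambda_k$ are local coordinates, and $\partial/\partial\lambda_k$ is proportional to $\rr_k$.

Let $\Xc_s$ be the flow $\Xc_sJ_i=\partial(\partial h_s/\partial J_i)$. Let $\Xc_\gamma$ be the flow sending each $e_k$ to the part of $\gamma U_k-U_k$ of differential degree one.

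\begin{lemma}\label{lem:flows}
Near a generic point, Lemma~\ref{lem:hydro} applies to $\Xc_\gamma$, and to $\Xc_s$ whenever $s\ge2$ and $N\nmid s$.
\end{lemma}
\begin{proof}
Write $L=(\partial+J_1)L'$. Then $\gamma L-L=[L',\partial+J_1]$, so
\[
 \Xc_\gamma P=\frac{P_\xi\,\partial J_1-\partial P}{\xi+J_1}.
\]
The speeds of $\Xc_\gamma$ are therefore $-(\xi_k+J_1)^{-1}$, which are distinct.

Differentiating under the residue shows that $h=h_s$ satisfies the Euler--Poisson--Darboux equations
\begin{equation}\label{eq:EPD}
 (J_i-J_j)h_{ij}=-\frac sN(h_i-h_j),
\end{equation}
where subscripts denote partial derivatives. The rows of the Hessian sum to zero, and so do the entries of $\rr=\rr_k$. Hence
\[
 \sum_jh_{ij}\rr_j=\sum_jh_{ij}(J_i-J_j)\rr_i\rr_j=\frac sN(\rr\cdot\nabla h)\,\rr_i .
\]
So $\Xc_s$ is diagonal in the $\lambda_k$, with speeds $v_k=\frac sN\rr_k\cdot\nabla h$. The monodromy of the critical points is the full symmetric group. If two speeds agreed identically, the Hessian would thus be scalar on a space of dimension at least two. It would then be constant, which is impossible in degree $s+1\ge3$.

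It remains to check that each speed varies along its own $\rr_k$. The variety of pairs $(J,\xi_k)$ is defined by $e_{N-1}(J+\xi_k)=0$ and is irreducible, so one point suffices. Take $J=(a,0,\dots,0)$ and $\xi_k=-a(N-1)/N$. Modulo translation, $\rr_k$ points along this line. On the line, $\xi_k+J_1=a/N$ is not constant. The derivative of $v_k$ along $\rr_k$ is a nonzero multiple of $\nabla^3h(\rr_k,\rr_k,\rr_k)$. It is nonzero because $h_s(a,0,\dots,0)=\binom{s/N}{s+1}a^{s+1}$.
\end{proof}

\subsection{Densities without derivatives}
\begin{lemma}\label{lem:EPD}
Let $s'\ge2$ and $N\nmid s'$. Let $h$ be a symmetric translation-invariant polynomial of degree $s+1$. If $\Xc_{s'}h$ is a total derivative, then $h\in\C h_s$.
\end{lemma}
\begin{proof}
The hypothesis says that the Hessians of $h$ and $h_{s'}$ commute. By Lemma~\ref{lem:flows}, the Hessian of $h$ is then a combination of the matrices $A=\rr_k\rr_k^{\mathsf T}$. Since $\rr_k\cdot J=N$, each of these satisfies
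\[
 (J_i-J_j)A_{ij}=-\tfrac1N\bigl((AJ)_i-(AJ)_j\bigr).
\]
Euler's identity now gives \eqref{eq:EPD} for $h$.

Put $m=s/N$ and $h=\sum c_\alpha J^\alpha$. The equations become
\[
 (\alpha_j+1)(\alpha_i-m)\,c_{\alpha+1_j}=(\alpha_i+1)(\alpha_j-m)\,c_{\alpha+1_i}.
\]
If $m\notin\Z$, they determine $h$ up to a scalar.

Suppose $m\in\Z$. For a homogeneous translation-invariant solution, the gradient determines both the value and all second derivatives. The space of such solutions thus has dimension at most $N-1$. The polynomials $\int_{-J_i}^{-J_j}P^m\,d\xi$ are solutions, and they span the standard $(N-1)$-dimensional representation of $S_N$. It has no invariants, so $h=0$.
\end{proof}

\section{Commutativity, uniqueness, and specialization}\label{sec:comm}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1. Invariant classes.} Keep $\epsilon=1$. Let $a\in\Fc$ be nonzero and $\gamma$-invariant, with lowest term $\bar a\in\Pc/\partial\Pc$ of differential degree $p$. Elements of $\Pc$ are $\gamma$-invariant, and normal ordering raises the degree by two. The part of $\gamma a-a$ of degree $p+1$ is therefore $\Xc_\gamma\bar a$. Lemmas~\ref{lem:hydro} and~\ref{lem:flows} force $p=0$. Thus an invariant class is determined by its derivative-free part.

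The class $\{I_{s'},I_s\}$ is invariant and has no derivative-free part, so it vanishes. Likewise $I_s=0$ if $N\mid s$. At $\hbar=0$ the class of $\Res L^{s/N}$ is invariant, because $\gamma L$ is conjugate to $L$. Its derivative-free part is $h_s$. This proves (iii), and (i) for $\epsilon=1$.

\textbf{Step 2. All parameters.} For $N\ge3$, the weight-three part of $\Fc$ is spanned by $C=[U_3]$. For $N=2$, the weight-four part is spanned by $C=[U_2(-1)U_2]$. In either case $C$ is a nonzero constant multiple of $I_2$ or $I_3$, and it is polynomial in $(\epsilon,\hbar)$.

In the basis of Section~\ref{sec:W}, the operator $\{C,\cdot\}$ is block triangular with respect to the differential degree. Its leading blocks are given by $\Xc_2$ or $\Xc_3$, up to a constant. They do not depend on the parameters, and they are injective in positive degree by Lemma~\ref{lem:hydro}. Choose left inverses for them. Starting from $h_s$, solve $\{C,a\}=0$ degree by degree using these inverses. The resulting class is polynomial in $(\epsilon,\hbar)$. For $\epsilon\ne0$ it is the rescaled $I_s$, since that class is a solution with the same derivative-free part. The identities in (i) now extend to $\epsilon=0$.

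\textbf{Step 3. The centralizer.} Fix any $(\epsilon,\hbar)$, and let $a\ne0$ have weight $s+1$ and commute with $I_{s'}$. Its lowest term is conserved by $\Xc_{s'}$. By Lemmas~\ref{lem:hydro} and~\ref{lem:EPD}, that term is a nonzero multiple of $h_s$. Subtract the same multiple of $I_s$. The difference commutes with $I_{s'}$ and has no derivative-free part, so it is zero.
\end{proof}

\section{Highest-weight eigenvalues and WKB periods}\label{sec:vac}
\subsection{The Jack basis}
From now on $L(w_a)$ is built from the fields on the cylinder. Applying $a\mapsto a(w)$ to the coefficients of $\Lc$ gives $\hat\Lc\in\Psi^N$. By \eqref{eq:fusion} and \eqref{eq:zhu},
\[
 \hat\Lc=\Delta^\kappa L(w_1)\cdots L(w_m)\Delta^{-\kappa},\qquad\hat I_s=\Tr_s\hat\Lc,
\]
where $\Tr_s$ now includes taking the constant term in $e^w$.

Put $z_a=e^{w_a}$ and $p_k=\sum z_a^k$. Let $\Hc$ and $S(u):=M(u)$ be the operators of Lemma~\ref{lem:fusion} for the trigonometric $\wp$. By Wick's theorem, the matrix elements of $L(w_1)\cdots L(w_m)$ on $\Fock$ are polynomials in the $p_{\pm k}$ and the $S(u_i)$. In particular,
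\begin{equation}\label{eq:wick}
 L(w_1)\cdots L(w_m)|u\rangle=\prod_{i=1}^Ne^{-\Phi_i}S(u_i)e^{\Phi_i}\,|u\rangle,
 \qquad\Phi_i=\sum_{k\ge1}\frac{J_{i,-k}\,p_k}k .
\end{equation}

For generic $\mu\in\C^m$, the operator $\Hc$ has a unique eigenfunction $P_\mu=z^\mu(1+\cdots)$ given by a series in the ratios $z_{a+1}/z_a$. Lemma~\ref{lem:fusion} gives
\[
 S(u)P_\mu=\prod_a(u+\mu_a)\,P_\mu .
\]
These equations determine the coefficients of $P_\mu$ as rational functions, regular whenever no difference $\mu_a-\mu_b$ is an integer.

Let $\delta_a=\frac{m+1}2-a$ and $\tilde\Delta=\prod_{a<b}2\sinh\frac{w_a-w_b}2$. For a partition $\lambda$, $\tilde\Delta^\kappa P_{\lambda-\kappa\delta}$ is the Jack polynomial with parameter $-1/\kappa$. The Pieri rule \cite[VI, (6.24) and \S10]{Mac} extends by rationality to
\begin{equation}\label{eq:pieri}
 e_r(z)P_\mu=\sum_{|T|=r}\ \prod_{\substack{a\in T,\ b\notin T\\b<a}}g(\mu_b-\mu_a)\ P_{\mu+1_T}.
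\end{equation}

Now let $\kappa=n/m$. Then $\kappa(a-b)\notin\Z$ for $a\ne b$. The space
\[
 \mathcal M_y=\tilde\Delta^{-\kappa}e_m(z)^y\,\C[z^{\pm1}]^{S_m}
\]
has the basis $P_\mu$, where $\mu_a=\lambda_a-\kappa\delta_a+y$ and $\lambda_1\ge\dots\ge\lambda_m$ are integers. Multiplying by $\Delta^\kappa$ and expanding in $X$ gives a map
\begin{equation}\label{eq:quot}
 \mathcal M_y\longrightarrow e^{myw}\C[e^{\pm w}]\otimes V .
\end{equation}
It intertwines $L(w_1)\cdots L(w_m)$ with $\hat\Lc$. The same statement for a single current shows that $S(u)$ descends to an element of $\Psi^1$. On $P_\mu$, the operator $\xi$ acts by the mean $\bar\mu$ of the $\mu_a$. The kernel described next is a case of the ideals of \cite{FJMM1}.

\begin{lemma}\label{lem:alcove}
The map \eqref{eq:quot} is onto. Its kernel is spanned by the $P_\mu$ with $\lambda_1-\lambda_m>n$.
\end{lemma}
\begin{proof}
On the torus $e_m(z)=1$, symmetric Laurent polynomials realize arbitrary symmetric jets at the $m$ scalar points. Averaging over the $m$-th roots of unity gives arbitrary jets at the identity in any prescribed degree. This proves surjectivity.

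The kernel is stable under $S(u)$, whose joint spectrum is simple. So it is spanned by some of the $P_\mu$. It is also stable under $e_1(z)$. Suppose it contains $P_\mu$ with $\lambda_1-\lambda_m\le n$. Add a box in the first row that is shorter than $\lambda_1$. The coefficient in \eqref{eq:pieri} is nonzero: $g(\mu_b-\mu_a)$ vanishes only if $b=a-1$ and $\lambda_b=\lambda_a$, or if $(b,a)=(1,m)$ and $\lambda_1-\lambda_m=n+1$. Repeating this, we reach a rectangle, whose image is nonzero. This is a contradiction.

Modulo $(1,\dots,1)$, there are $\binom{m+n-1}n$ sequences with $\lambda_1-\lambda_m\le n$. By \eqref{eq:dim}, this is the total dimension of the target in $m$ consecutive degrees. Every other $P_\mu$ therefore lies in the kernel.
\end{proof}

\subsection{Lattice paths}
The coefficients of $S(0)\in\Psi^1$ act by the elementary symmetric functions of the $\mu_a-\bar\mu$. For $F$ as in \eqref{eq:period}, the expansion of $\prod_aF(\mu_a)$ at large $\xi=\bar\mu$ therefore defines an element $F(\hat\mu)\in\Psi^N$.

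\begin{proposition}\label{prop:period}
We have $\Tr_sF(\hat\mu)=E_s(F)$.
\end{proposition}
\begin{proof}
Let $\mathbb E$ be the average over all $k\in\Z_{\ge0}^m$ with $\sum k_a=n$. Put $d_a=\sum_{b<a}(k_b-\kappa)$, and let $\bar d$ be the mean of the $d_a$. Since $\mu_a-\mu_{a+1}=\lambda_a-\lambda_{a+1}-\kappa$, Lemma~\ref{lem:alcove} gives
\begin{equation}\label{eq:centred}
 \tau\bigl(F(\hat\mu)\bigr)=\mathbb E\prod_aF(\xi+d_a-\bar d).
\end{equation}

On the other hand $\rho=\sum_{k\ge0}z^{k-\kappa}$. So the constant term in $z$ of $z^{-y}(\rho F(\theta))^mz^y$ is $\sum_k\prod_aF(y+d_a)$. The constant term of $\rho^m(1-z)^{-j}$ is $\binom{m+j+n-1}n$, and its ratio to the value at $j=0$ is the right side of \eqref{eq:beta}. Hence $E_s(F)$ is the coefficient of $y^{Nm-s-1}$ in
\begin{equation}\label{eq:uncentred}
 \mathbb E\prod_aF(y+d_a),
\end{equation}
continued to $m=s/N$.

To compare the two averages, use
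\[
 \mathbb E\prod_a\binom{k_a}{r_a}=\frac{n(n-1)\cdots(n-r+1)}{(m)_r},\qquad r=\sum r_a .
\]
Summing over the positions $a$ shows that the average of any product of power sums of the $d_a$ is rational in $m$ and polynomial in $\kappa$, with poles only at $m\in\Z_{\le0}$. By Taylor's formula in $\bar d$, the series \eqref{eq:centred} at $\xi=y$ and \eqref{eq:uncentred} differ by the $y$-derivative of a series $\sum c_jy^{Nm-j}$ with coefficients of this kind. The coefficient of $y^{Nm-s-1}$ in that derivative is $(Nm-s)c_s$, which vanishes at $m=s/N$.
\end{proof}
By \eqref{eq:wick}, the vacuum expectation of $\hat\Lc$ is $f(\hat\mu)$. This proves Theorem~\ref{thm:spec}(i). Equation~\eqref{eq:centred} also shows that
\begin{equation}\label{eq:triangular}
 E_s(F)=\frac sN\,[y^{-s-1}]\log(F/y^N)+\text{a polynomial in $\kappa$ and the earlier coefficients}.
\end{equation}

\section{Bethe vectors and completeness}\label{sec:bethe}
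As in the intermediate long wave hierarchy, we introduce a twist $e^t$. It is needed only for completeness. Define formal series in $t$ by
\[
 \hat I_s(t)=\Tr_s\bigl(\hat\Lc\,e^{tm\xi}\bigr),\qquad E_s(F;t)=\Tr_s\bigl(F(\hat\mu)e^{tm\xi}\bigr),
\]
and put
\[
 b_j=e^t\frac{f(x_j+1)}{f(x_j)}-\prod_{k\ne j}\sigma(x_j-x_k).
\]
For now $x_1,\dots,x_\ell$ are indeterminates. A series is \emph{regular} if it lies in $\C[\kappa,u,x][[t]]$ after multiplication by a finite product of the factors that admissibility requires to be nonzero.

\subsection{Bethe vectors}
Take $\ell$ further variables $\zeta_j$. Let $\mathcal N$ be the span of the $P_{x+\nu}(\zeta)$ with $\nu\in\Z_{\ge0}^\ell$, modulo those with some $\nu_j\ge2$. It has the basis $P_{x^T}$, where $x^T=x+1_T$. Define
\[
 \eta_jP_{x^T}=\prod_{k<j}g(x^T_k-x_j)\,P_{x^{T\cup\{j\}}}\quad(j\notin T),\qquad\eta_jP_{x^T}=0\quad(j\in T).
\]
Since $g(1-v)=g(v)$, these operators satisfy
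\[
 \eta_j^2=0,\qquad\eta_j\eta_k=\sigma(x_j-x_k)\,\eta_k\eta_j .
\]
Let $\Lambda$ be the algebra they generate. It is spanned by the products $\eta_T$ taken in increasing order. By \eqref{eq:pieri},
\[
 e_r(\zeta)=\sum_{|T|=r}\eta_T\prod_{k<j,\ k,j\in T}g(x_k-x_j)^{-1},
\]
so every $p_k(\zeta)$ with $k\ge1$ lies in $\Lambda$. Let $D_t$ act on $P_{x^T}$ by $e^{t|T|}\prod_jf(x_j^T)$.

Conjugation by $S(u_i)$ rescales each $\eta_j$. So \eqref{eq:wick}, written in the variables $\zeta$, acts on $\mathcal N$ as $\mathcal BD_0$ for some $\mathcal B\in\Fock\otimes\Lambda$. Let $\langle A\rangle$ be the coefficient of $P_{x+(1,\dots,1)}$ in $AP_x$. Define
\[
 \boxed{B(x):=\langle\mathcal BD_0\rangle\in\Fock_\ell .}
\]
The coefficient of $J_{1,-1}^\ell$ in $e^{-\Phi_1}S(u_1)e^{\Phi_1}$ is $e_\ell(\zeta)$, and $\langle e_\ell(\zeta)\rangle=1$. The coefficient of $J_{1,-1}^\ell$ in $B(x)$ is therefore $\prod_j\prod_{i\ge2}(x_j+u_i)$. Thus $B(x)\ne0$ at every admissible point.

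\begin{proposition}\label{prop:ABA}
The vector $\hat I_s(t)B(x)-E_s(f_Q;t)B(x)$ equals $\sum_jb_jC_j$ for some regular vectors $C_j$.
\end{proposition}
\begin{proof}
\textbf{Step 1. The Bethe equations as a trace property.} For $A\in\Lambda$, the relations above give
\begin{equation}\label{eq:twisted}
 \langle AD_t\eta_j\rangle-\langle\eta_jAD_t\rangle=b_j\langle A\eta_jD_t\rangle .
\end{equation}
So, modulo the $b_j$, elements of $\Lambda$ can be moved cyclically past elements of $\Lambda D_t$ inside $\langle\cdot\rangle$.

\textbf{Step 2. An intertwiner.} Fix $(m,n)$ and a generic $y$. Consider the $m+\ell$ variables $(z,\zeta)$, expanded for $|z_a|\gg|\zeta_j|$. Their Hamiltonian is
\[
 \Hc=\Hc_z+\Hc_\zeta-2\hbar\sum_{k\ge1}k\,p_{-k}(z)p_k(\zeta).
\]
On $\mathcal M_y\otimes\mathcal N$ we solve $\Hc G=G(\Hc_z+\Hc_\zeta)$ in the form $G=\sum_TG_T\eta_T$. Here $G_\varnothing=1$, and $G_T$ lowers the degree in $z$ by $|T|$. The equation expresses
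\[
 [\Hc_z,G_T]+\sum_{j\in T}(2x_j+1)\,G_T
\]
as a combination of the $p_{-k}(z)G_{T'}$ with $T'\subsetneq T$.

We have $\Hc_z=m\xi^2+\sum_a(\mu_a-\bar\mu)^2$, so the displayed expression is $G_T(-2|T|\xi)$ plus terms of lower order in $\xi$. The solution is thus unique and rational in $y$. It preserves the kernel of \eqref{eq:quot}, because $\Hc_z$ is diagonal in the Jack basis. Solving the same recursion in powers of $\xi^{-1}$ shows that its expansion belongs to $\Psi^0\otimes\Lambda$, with regular coefficients.

Before passing to the quotient $\mathcal N$, the same recursion produces the unique eigenvector of $\Hc$ with leading term $P_\mu\otimes P_{x^T}$. The operators $S(u)$ in $m+\ell$ variables commute with $\Hc$, so this eigenvector is $P_{(\mu,x^T)}$. Hence $G$ sends $P_\mu\otimes P_{x^T}$ to $P_{(\mu,x^T)}$.

\textbf{Step 3. Two evaluations.} Put $Z=\hat\Lc\,e^{tm\xi}\,\mathcal BD_t$. Then $\Tr_s\langle Z\rangle=\hat I_s(t)B(x)$.

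By construction, $Z$ is the operator \eqref{eq:wick} in $m+\ell$ variables, multiplied on the right by $e^{t(\deg-\sum x_j)}$. Here $\deg$ is the total degree, which commutes with $G$. So $G^{-1}ZG$ is the matrix of this operator in the basis $P_{(\mu,x^T)}$.

By \eqref{eq:pieri}, the factors of \eqref{eq:wick} can only raise the entries of $(\mu,x)$. The constant term in $e^w$ therefore leaves $\mu$ fixed. It is computed exactly as $B(x)$ is, with two changes. Raising $x_j$ gives the extra factor $\prod_ag(\mu_a-x_j)$, and $S(u_i)$ gives the extra factor $\prod_a(u_i+\mu_a)$. Thus the constant term of $\langle G^{-1}ZG\rangle$ is $f_Q(\hat\mu)e^{tm\xi}B(x)$. This holds for every $(m,n)$, so
\[
 \Tr_s\langle G^{-1}ZG\rangle=E_s(f_Q;t)B(x).
\]
Finally, $G^{-1}\in\Psi^0\otimes\Lambda$, and $ZG$ has values in $\Lambda D_t$. By Lemma~\ref{lem:cyc} and \eqref{eq:twisted}, moving $G^{-1}$ to the right end changes the trace by a regular combination of the $b_j$.
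\end{proof}

Set $t=0$. For $\hbar\ne0$, the eigenvalue $E_1(f_Q)=E_1(f)-\hbar\ell/N$ shows that $B(x)\in\Fock_\ell$ has level $\ell$ with respect to $\W$. So it lies in $\Fock^0_\ell$. This proves Theorem~\ref{thm:spec}(ii).

\subsection{Solutions near the classical limit}
Let $K$ be an algebraic closure of $\C((t))$. Fix a generic $u$, so that $u_i-u_j\notin\Z$ for $i\ne j$ and $f(y+k)-f(y)$ has $N-1$ simple roots for $1\le k\le\ell$. Hermite zeros play a similar role below to the one they play in the counting of monster potentials \cite{CM}.

\begin{lemma}\label{lem:strings}
The equations $b_j=0$ have $\dim\Fock^0_\ell$ admissible solutions in $K[[\sqrt\kappa]]^\ell$ whose values at $\kappa=0$ lie in $\C[[t]]^\ell$ and are distinct as multisets.
\end{lemma}
\begin{proof}
\textbf{Step 1. Types.} For each $k\le\ell$, the simple roots lift to $N-1$ solutions $\beta\in\C[[t]]$ of
\begin{equation}\label{eq:type}
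 e^{kt}f(\beta+k)=f(\beta).
\end{equation}
Call $(k,\beta)$ a \emph{type}. The series $\beta$ is not constant, since $f$ has no two roots differing by $k$.

Suppose that $\beta+j$, with $j\in\Z$, solves \eqref{eq:type} with $k'\ge1$ in place of $k$. Eliminating $e^t$ gives the identity of rational functions
\[
 \Bigl(\frac{f(y)}{f(y+k)}\Bigr)^{k'}=\Bigl(\frac{f(y+j)}{f(y+j+k')}\Bigr)^k .
\]
Comparing zeros and poles gives $j=0$ and $k'=k$. So different types do not differ by integers. Moreover $e^{rt}f(\beta+r)/f(\beta)\notin\{0,1\}$ for $0<r<k$.

\textbf{Step 2. Strings.} Choose a multiset of types with $\sum k=\ell$. The number of choices is the coefficient of $q^\ell$ in $\prod_k(1-q^k)^{1-N}$, which is $\dim\Fock^0_\ell$. To each member attach a string of $k$ roots,
\[
 x_1=\beta+\sqrt\kappa\,\alpha,\qquad x_{r+1}=x_r+1+\kappa\gamma_r\quad(0<r<k).
\]
Replace the $k$ Bethe equations of the string by the products of the first $r$ of them, for $1\le r\le k$. Factors between two of these $r$ roots cancel, since $\sigma(v)\sigma(-v)=1$.

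For $r<k$, the product reduces at $\kappa=0$ to
\[
 e^{rt}\frac{f(\beta+r)}{f(\beta)}=\frac{\gamma_r}{\gamma_r-1}.
\]
By Step~1 this has a unique nondegenerate solution, with $\gamma_r\notin\{0,1\}$.

For $r=k$, take logarithms. To first order in $\hbar$,
\[
 \log\sigma(v)=\hbar\Bigl(\frac2v-\frac1{v-1}-\frac1{v+1}\Bigr).
\]
Another string of the same type, with parameter $\alpha'$, therefore contributes $(2k-2(k-1))\sqrt\kappa/(\alpha-\alpha')+O(\kappa)$. Strings of other types contribute $O(\kappa)$. After division by $\sqrt\kappa$, the equation reduces to
\[
 C\alpha=\sum_{\alpha'\ne\alpha}\frac2{\alpha-\alpha'},\qquad
 C=\frac d{dy}\log\frac{f(y+k)}{f(y)}\Big|_{y=\beta}\ne0 .
\]
It is solved by $\sqrt{2/C}$ times the zeros of a Hermite polynomial. The Jacobian there is $C$ times the sum of the identity and a positive semidefinite real matrix, so it is invertible.

Hensel's lemma now gives a solution in $K[[\sqrt\kappa]]$. It is admissible, because the $\beta$ are nonconstant, different types do not differ by integers, the $\alpha$'s of one type are distinct, and $\gamma_r\notin\{0,1\}$. Its value at $\kappa=0$ determines the multiset of types.
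\end{proof}

\subsection{Removing the twist}
\begin{proof}[Proof of Theorem~\ref{thm:spec}(iii)]
Keep $u$ generic and put $\mathcal R=\C[\kappa][[t]]$. For a solution from Lemma~\ref{lem:strings}, Taylor expansion about its value at $\kappa=0$ defines an evaluation homomorphism $\C[\kappa,x][[t]]\to K[[\sqrt\kappa]]$. This homomorphism is injective on $\mathcal R$. By Proposition~\ref{prop:ABA}, the nonzero vector $B(x)$ over $K((\sqrt\kappa))$ is a joint eigenvector of the $\hat I_s(t)$.

\textbf{Step 1. The eigenvalues determine the roots.} Every annihilation operator carries a factor $\hbar$, and $g\equiv1$ modulo $\hbar$. We may therefore write
\[
 \hat I_s(t)=E_s(f;t)+\hbar\hat K_s,\qquad E_s(f_Q;t)=E_s(f;t)+\hbar K_s .
\]
Here $\hat K_s\in\operatorname{End}(\Fock_\ell)\otimes\mathcal R$, and $K_s\in\C[\kappa,p_1,\dots,p_\ell][[t]]$, where now $p_k=\sum x_j^k$. At $t=0$, equation \eqref{eq:triangular} gives $K_1=-\ell/N$ and
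\[
 K_s=-\frac{s^2}Np_{s-1}+\text{a polynomial in }\kappa,u,p_1,\dots,p_{s-2}\qquad(s\ge2).
\]
So we can invert:
\begin{equation}\label{eq:invert}
 p_k=\Pi_k(K_2,\dots,K_{\ell+1}),\qquad1\le k\le\ell,
\end{equation}
where each $\Pi_k$ is a series in $t$ with polynomial coefficients. Distinct solutions thus have distinct joint eigenvalues, and their Bethe vectors are linearly independent.

\textbf{Step 2. A basis.} At $t=0$, the operator $-N\hat K_1$ is the level with respect to $\W$. It is diagonalizable on $\Fock_\ell$, and its eigenspace for the eigenvalue $\ell$ is $\Fock^0_\ell$. This splitting lifts to a $\hat K_1$-invariant splitting $\Fock_\ell\otimes\mathcal R=\Fock'\oplus\Fock''$, in which $\Fock'$ reduces to $\Fock^0_\ell$.

On $\Fock''$, the determinant of $\hat K_1-K_1$ is a unit of $\C[\kappa,x][[t]]$. Hence all the Bethe vectors lie in $\Fock'\otimes K((\sqrt\kappa))$. By Lemma~\ref{lem:strings} and Step~1 they form a basis of this space. In particular, the $\hat K_s$ preserve $\Fock'$ and commute on it.

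\textbf{Step 3. Specialization.} Substitute the $\hat K_s$ into \eqref{eq:invert}, and let $\hat Q$ be the monic polynomial with the resulting power sums. On each Bethe vector, $\hat Q$ acts by the corresponding $Q$. Two identities therefore hold on the Bethe basis. First, $\hat I_s(t)=E_s(f_{\hat Q};t)$. Second, $\hat Q$ divides \eqref{eq:bethe}, with $e^tf(y+1)$ in place of $f(y+1)$. By injectivity of the evaluation, both hold on $\Fock'$ over $\mathcal R$.

Now set $t=0$. We obtain the asserted identities on $\Fock^0_\ell$, for all $\kappa$ and generic $u$. At $t=0$ the $\Pi_k$, and hence $\hat Q$, are polynomial in $\kappa$ and $u$. The identities therefore hold for all $u$.
\end{proof}

\appendix
\section{Low-weight formulas and checks}
Let $N=2$ and $u=(p,-p)$. Then $c=1-6/\hbar$, and the highest weight is $\mathsf h=(p^2-\frac14)/\hbar$. We have $\hat I_3=\frac38\hbar^2\,\mathbf I$, where \cite{BLZ1}
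\[
 \mathbf I=2\sum_{k>0}L_{-k}L_k+L_0^2-\frac{c+2}{12}L_0+\frac{c(5c+22)}{2880}.
\]
The average of $\sum_a(d_a-\bar d)^2$ is $m(m-1)\hbar/12$. For an even series $F=y^2+a+by^{-2}+\cdots$, equation \eqref{eq:centred} then gives
\[
 E_1(F)=\tfrac12\bigl(a+\tfrac\hbar{24}\bigr),\qquad
 E_3(F)=\tfrac38\bigl(a^2+\tfrac\hbar4a+4b\bigr)+\text{a function of }\kappa .
\]

At level one the Bethe root is $-\frac12$, so $a=-p^2-\hbar$ and $b=\hbar^2\mathsf h$. The eigenvalue of $\mathbf I$ exceeds its highest-weight value by $6\mathsf h+1-\frac{c+2}{12}$. This agrees with its action on $L_{-1}|\mathsf h\rangle$.

At level two the roots $-\frac12\pm v$ solve the Bethe equations when
\[
 8v^4-(\hbar+2)v^2=\hbar^2\mathsf h .
\]
The excess is then $12\mathsf h+8-\frac{c+2}6+e$, with $e=-24v^2/\hbar$. The equation for $v$ becomes
\[
 e^2-(c-4)e-72\mathsf h=0 .
\]
This is the characteristic equation of $\left(\begin{smallmatrix}c-4&12\mathsf h\\6&0\end{smallmatrix}\right)$. After the same scalar shift, that is the matrix of $\mathbf I$ on $L_{-2}|\mathsf h\rangle$ and $L_{-1}^2|\mathsf h\rangle$ recorded in \cite[\S2.1]{KP}.

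\end{document}
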